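\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\one}{{\mathbf 1}}

\begin{document}

\title{Maximal operator\\
for polynomially modulated singular integrals\\
with Dini kernels and rough kernels}
\author{Claude}
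\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Mathematics Subject Classification}\ \
Primary 42B20\,; Secondary 42B25, 47G30.

\begin{abstract}
We determine the moduli of continuity for which Carleson's theorem holds
for all Calder\'on--Zygmund operators: they are exactly the Dini moduli.
Under the Dini condition we allow polynomial phases and maximal truncations,
obtain $L^p$ bounds for $1<p<\infty$,
and show that the weak $L^p$ norm is $O(1/(p-1))$ as $p\to1$.
For homogeneous kernels we remove all smoothness.
The angular part may be any mean zero function in $H^1(S^{n-1})$,
or any bounded mean zero function depending measurably on the point.
The main idea is to adapt the width of the tiles to the roughness of the kernel.
\end{abstract}

\section{Introduction}

Let $a(x,\xi)$ be a symbol with
$|\partial_\xi^\alpha\partial_x^\beta a(x,\xi)|\le c_{\alpha,\beta}|\xi|^{|\beta|-|\alpha|}$,
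and assume that the adjoint of $a(x,D)$ annihilates constants.
Write $e(t):=\exp(2\pi i t)$.
Sawano \cite{Sa} proved that
\begin{equation}\label{eq:sawano}
f\mapsto\sup_{\xi\in{\mathbb Q}^n}|a(x,D)[e(\xi\,\cdot)f]|
\end{equation}
is of weak type $(2,2)$ and bounded on $L^p(\R^n)$ for $1<p<\infty$.
This extends the theorems of Carleson \cite{Ca}, Hunt \cite{Hu}, Sj\"olin \cite{Sj}
and Pramanik and Terwilleger \cite{PT}.
The operator $a(x,D)$ is a Calder\'on--Zygmund operator with a smooth kernel.
In this paper we find out how much of that smoothness is needed.

We first fix some notation.
A modulus of continuity is a continuous, nondecreasing, subadditive function
$\omega$ on $[0,\infty)$ with $\omega(0)=0$.
An $\omega$-Calder\'on--Zygmund operator is an $L^2(\R^n)$-bounded operator $T$
given, off the support of its argument, by a kernel $K$ with
$|K(x,y)|\le C_K|x-y|^{-n}$ and
\begin{equation}\label{eq:smooth}
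|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|
\le\omega\left(\frac{|x-x'|}{|x-y|}\right)\frac1{|x-y|^n}
\end{equation}
for $|x-x'|\le|x-y|/2$. Set
\[
\|\omega\|_{\rm Dini}:=\int_0^1\omega(t)\,\frac{dt}t,\qquad
[T]:=\|T\|_{2\to2}+C_K+\|\omega\|_{\rm Dini}.
\]
Fix $d\ge1$, let $\cQ$ be the space of real polynomials on $\R^n$ of degree at most $d$,
and define
\[
\cC_Kf(x):=\sup_{Q\in\cQ}\ \sup_{0<r<R}
\left|\int_{r<|x-y|<R}K(x,y)e(Q(y))f(y)\,dy\right|.
\]
The constants $c,C>0$ and those implicit in $\lesssim$ and $\simeq$
depend only on $n$, $d$ and the parameters shown as subscripts.

Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $\omega$ be a modulus of continuity.
\begin{enumerate}
\item
If $\|\omega\|_{\rm Dini}<\infty$, then every $\omega$-Calder\'on--Zygmund operator satisfies
\begin{align*}
\|\cC_Kf\|_p&\lesssim_p[T]\,\|f\|_p&&(1<p<\infty),\\
\|\cC_Kf\|_{p,\infty}&\lesssim\frac{[T]}{p-1}\,\|f\|_p&&(1<p\le2).
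\end{align*}
\item
If $\|\omega\|_{\rm Dini}=\infty$, then there is an $\omega$-Calder\'on--Zygmund operator
of convolution type for which $\cC_K$ is not of weak type $(p,p)$ for any $1\le p<\infty$,
even when $d=1$.
\end{enumerate}
\end{theorem}

Homogeneous kernels need no modulus of continuity at all.
Write $\cC_\Omega$ for $\cC_K$ when
$K(x,y)=\Omega\big(\frac{x-y}{|x-y|}\big)|x-y|^{-n}$.
Let $\cO$ be the set of functions on $S^{n-1}$ with $|\Omega|\le1$ and $\int\Omega=0$.

\begin{theorem}\label{thm:rough}
Let $n\ge2$ and $1<p<\infty$. Then
$\big\|\sup_{\Omega\in\cO}\cC_\Omega f\big\|_p\lesssim_p\|f\|_p$.
\end{theorem}

The supremum over $\Omega$ is inside the norm.
Thus the kernel, and with it the homogeneous symbol,
may depend on $x$ in a merely measurable way.

\begin{corollary}\label{cor:H1}
Let $n\ge2$, $\Omega\in H^1(S^{n-1})$ and $\int\Omega=0$.
Then $\cC_\Omega$ is bounded on $L^p$ for $1<p<\infty$.
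In particular, this holds for mean zero $\Omega\in L\log L(S^{n-1})$.
\end{corollary}

Let us compare these statements with earlier work.
The function in (\ref{eq:sawano}) is at most $\cC_Kf+C_a|f|$ almost everywhere,
so Theorem \ref{thm:main} contains the results of \cite{Sa}.
After the work of Stein and Wainger \cite{SW} and Lie \cite{Lie2} on polynomial phases,
Zorin-Kranich \cite{ZK} proved the $L^p$ bounds for H\"older kernels, $\omega(t)=Ct^\delta$.
See \cite{BDJST} for H\"older kernels on metric spaces.
The order $1/(p-1)$ was obtained by Di Plinio and Fragkos \cite{DF}
for smooth Fourier multipliers and linear phases.
As far as we know, it is new for polynomial phases even when $K(x,y)=1/(x-y)$.
Rough kernels were studied by Ding and Liu \cite{DL} for phases without linear terms,
and an odd $\Omega$ can be handled by the method of rotations.
We know of no earlier proof of Corollary \ref{cor:H1} for even bounded $\Omega$,
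even with $d=1$.
We do not claim that the order $1/(p-1)$ is optimal.
Nor do we extend to our setting the $L\log L$ theorem for Fourier series
in the recent preprint \cite{OA}.

Our proof does not use any form of Carleson's theorem, but it borrows several ideas.
The selection of trees by counting and the orthogonality of separated trees
are due to Fefferman \cite{Fe}.
We follow Lie \cite{Lie1,Lie2} and Zorin-Kranich \cite{ZK}
in the packing of tops, the treatment of single layers
and the $L^1$ estimate at each density.
The use of random grids follows Hyt\"onen \cite{Hy}.
Dyadic representations for mild kernels go back to \cite{GH},
and the $T1$ theorem under the Dini condition was recently proved by Li \cite{Li}.
The new points are tiles widened according to the roughness of the kernel,
a forest argument applied at two different widths,
and the smoothing estimate in Lemma \ref{lem:osc}.

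Section \ref{sec:prelim} collects notation and known results.
In Section \ref{sec:formula} we decompose $T$ into dyadic model operators
and reduce Theorem \ref{thm:main} to a basic estimate for them.
Section \ref{sec:cotlar} contains an estimate of Cotlar type.
The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proofs},
and Section \ref{sec:rough} treats rough kernels.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations on cubes and polynomials}

A dyadic grid is a nested family $\cD=\bigcup_{s\in\Z}\cD_s$,
where $\cD_s$ is a translate of the standard partition of $\R^n$ into cubes of side $2^s$.
Cubes in $\cD_s$ have \emph{scale} $s$, and $I_s(x)$ is the one containing $x$.
A dyadic cube $L\subset I$ has \emph{depth} $t$ in $I$ if $\ell(L)=2^{-t}\ell(I)$.
The parent of $L$ is $\hat L$.
We write $\langle f\rangle_I$ for the mean over $I$
and $E_s$ for the conditional expectation on $\cD_s$.
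Put $\Delta_s:=E_{s-1}-E_s$ and $\Delta_I:=\one_I\Delta_s$ for $I\in\cD_s$.
The uncentered Hardy--Littlewood maximal operator over cubes is $M$,
and $M_qf:=(M|f|^q)^{1/q}$.

Set $\|Q\|_I:=\sup_{x,y\in I}|Q(x)-Q(y)|$ and $\nu:=\dim\cQ$.
For cubes $L\subset I$, $Q\in\cQ\setminus\{0\}$ and $\rho>0$ we have
\begin{gather}
\left(\frac{\ell(L)}{\ell(I)}\right)^d\|Q\|_I\lesssim\|Q\|_L
\lesssim\frac{\ell(L)}{\ell(I)}\|Q\|_I,\label{eq:growth}\\
|\langle e(Q)\rangle_I|\lesssim\|Q\|_I^{-1/d},\qquad
\big|\{y\in I:|Q(y)|\le\rho\sup_I|Q|\}\big|\lesssim\rho^{1/d}|I|.\label{eq:vdc}
\end{gather}
The first line follows from the equivalence of norms on $\cQ$.
The second consists of the van der Corput and sublevel set estimates
(see \cite[Section 2]{SW}).
For the seminorm $\|\cdot\|_I$, a ball of radius $R\ge1$
is covered by $O(R^\nu)$ unit balls centered in it.

\subsection{Notations on dyadic kernels and regions}

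\begin{definition}
\begin{enumerate}
\item
A \emph{dyadic kernel} is a family $\bK=\{K_I^\alpha\}$,
with $I\in\cD$ and $\alpha$ in a finite set,
of measurable functions such that $|K_I^\alpha|\le|I|^{-1}\one_{I\times I}$.
We require that $K_I^\alpha=0$ unless the scale of $I$ lies in a finite interval $\bS\subset\Z$.
\item
Let $o(s,t)$ be the supremum of $|I|\operatorname{osc}_{L\times L'}K_I^\alpha$
over all $\alpha$, all $I\in\cD_s$ and all $L,L'\subset I$ of depth $t$.
For $m\in\N$, we call $\bK$ \emph{$m$-regular} if $o(s,t)\le2^{m-t}$ for all $s,t$.
We put $H(\bK):=1+\sup_r\sum_{t\ge0}o(r+t,t)$.
\item
For $w\in\N\cup\{\infty\}$ define
\[
S_s^\alpha f(x):=\int K^\alpha_{I_s(x)}(x,y)f(y)\,dy,\qquad
S_{\sharp,w}f:=\max_{\alpha,\tau}\Big|\sum_{s\in\tau}S_s^\alpha f\Big|,
\]
where $\tau$ runs over the intervals of at most $w$ integers.
Put $S_\sharp:=S_{\sharp,\infty}$.
\end{enumerate}
\end{definition}

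If every $K_I^\alpha$ is constant on products of cubes of depth $m$, then $\bK$ is $m$-regular.
An $m$-regular kernel has $H(\bK)\lesssim m$.

\begin{definition}
A \emph{model kernel} of order $m$ is a dyadic kernel $\bK=\frac12(\bK'+\bK'')$,
without index $\alpha$, with the following properties.
The dyadic kernel $\bK'$ is $1$-regular.
The dyadic kernel $\bK''$ is $m$-regular and vanishes outside one residue class of scales modulo $m$.
Finally, the \emph{model operator} $\sum_sS_s$ of $\bK$ has norm at most $1$ on $L^2$.
\end{definition}

A model kernel of order $m$ is $m$-regular, and $H(\bK)\lesssim1$ uniformly in $m$.

\begin{definition}
Let $G$ be a bounded measurable set,
and let $x\mapsto(Q_x,\alpha_x)$ be a measurable map on $G$ with finite range.
A \emph{region} is a measurable set $\sigma\subset G\times\bS$
whose fibres $\sigma(x)$ are intervals of integers, possibly empty.
Its \emph{thickness} is $\max_x\#\sigma(x)$. We set
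\[
S_\sigma f(x):=\one_G(x)\sum_{s\in\sigma(x)}S_s^{\alpha_x}[e(Q_x)f](x).
\]
\end{definition}

Each term of this sum is at most $Mf(x)$ in modulus.
For every $Q\in\cQ$ we also have
\begin{equation}\label{eq:freeze}
|S_\sigma f(x)|\le\Big|\sum_{s\in\sigma(x)}S_s^{\alpha_x}[e(Q)f](x)\Big|
+2\pi\sum_{s\in\sigma(x)}\|Q_x-Q\|_{I_s(x)}\langle|f|\rangle_{I_s(x)}.
\end{equation}

\subsection{Two known results}

If $\|\omega\|_{\rm Dini}<\infty$, the maximal truncation of an
$\omega$-Calder\'on--Zygmund operator obeys Cotlar's inequality
\begin{equation}\label{eq:cotlar}
T_*f\lesssim M_{1/2}(Tf)+[T]\,Mf;
\end{equation}
see \cite[Appendix A]{HRT}.
We also use the dyadic representation theorem.

\begin{lemma}[\cite{Hy}]\label{lem:hyt}
Let $R$ be an $\omega$-Calder\'on--Zygmund operator,
where $\omega$ is a constant multiple of $t$ and $[R]\lesssim1$.
Then, in the weak sense, $R=\E\sum_{i,j\ge0}c_{ij}S^{ij}$ with $|c_{ij}|\lesssim2^{-c(i+j)}$.
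Here $S^{ij}=\sum_{I\in\cD}A_I$ for a random dyadic grid $\cD$.
The kernel of $A_I$ is bounded by $|I|^{-1}\one_{I\times I}$
and is constant on products of cubes of depth $\max(i,j)+1$.
Every subsum of $\sum_IA_I$ has norm at most $1$ on $L^2$.
\end{lemma}

\section{Dyadic decomposition formula
and some reductions of Theorem \ref{thm:main}}\label{sec:formula}

In this section $[T]\le1$.
Take a smooth function $\phi$ with $\one_{\{|z|\le1/4\}}\le\phi\le\one_{\{|z|\le1/2\}}$, and set
\[
K_s(x,y):=K(x,y)\big(\phi(2^{-s}(x-y))-\phi(2^{1-s}(x-y))\big).
\]
Fix $s_0<s_1$, and let $T^0$ have the kernel $\sum_{s=s_0}^{s_1}K_s$.
By (\ref{eq:cotlar}), $T^0$ is a Calder\'on--Zygmund operator
with modulus $C(\omega(t)+t)$, and $[T^0]\lesssim1$.

\subsection{Dyadic decomposition formula}

\begin{proposition}\label{prop:formula}
In the weak sense on $L^2$,
\[
T^0=U+\E\sum_lc_lS^{(l)},\qquad\sum_l|c_l|\lesssim1.
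\]
Here $|Uf|\le Mf$ for all $f$,
and each $S^{(l)}$ is a strong limit of model operators on a random dyadic grid.
\end{proposition}

\begin{proof}
Translate the standard grid by a uniformly distributed vector in $[0,2^{s_1})^n$.
For $s\le s_1$, two points $x,y$ lie in the same cube of $\cD_s$ with probability
$\pi_s(x,y)=\prod_i(1-2^{-s}|x_i-y_i|)_+$.
This is at least $2^{-n}$ on the support of $K_s$.
For $I\in\cD_s$ with $s_0\le s\le s_1$ put $K_I:=\one_{I\times I}K_s/\pi_s$,
and put $K_I:=0$ for other cubes.
Then $T^0$ has the kernel $\E\sum_IK_I$.
Moreover $|K_I|\lesssim|I|^{-1}$, and the oscillation of $K_I$
on products of cubes of depth $t$ is $O(\omega_t/|I|)$,
where $\omega_t:=\omega(2^{-t})+2^{-t}$.

Let $K_I^{(t)}$ be obtained by averaging $K_I$ over these products.
For $m=2,4,8,\dots$ put $V_I^m:=K_I^{(m)}-K_I^{(m/2)}$.
Then $|V_I^m|\lesssim\omega_{m/2}/|I|$ and $\iint V_I^m=0$.
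Since $\omega_t$ decreases,
\begin{equation}\label{eq:condense}
\sum_{m=2,4,8,\dots}m\,\omega_{m/2}\lesssim\sum_{t\ge1}\omega_t\lesssim1.
\end{equation}
We now make $V_I^m$ cancellative.
The functions $a(x):=\int V_I^m(x,y)\,dy$ and $b(y):=\int V_I^m(x,y)\,dx$
have mean zero, are $O(\omega_{m/2})$, and are constant on cubes of depth $m$.
For $L\subset I$ of depth less than $m$, put
\[
P^m_{I,L}(x,y):=\frac{\Delta_La(x)\one_L(y)+\one_L(x)\Delta_Lb(y)}{|L|}.
\]
This is $O(\omega_{m/2}/|L|)$ and is constant on products of children of $L$.
Let $B_I^m$ be the operator with kernel $V_I^m-\sum_LP^m_{I,L}$.
A dyadic paraproduct with bounded symbol is $L^2$-bounded,
so $\|B_I^m\|_{2\to2}\lesssim\omega_{m/2}$.
Both $B_I^m$ and its transpose annihilate $\one_I$.
Hence $B_I^m=D_IB_I^mD_I$, where $D_I:=\one_I(E_{s-m}-E_s)$ for $I\in\cD_s$.
When $s$ runs over a residue class $r$ modulo $m$,
the projections $D_I$ are mutually orthogonal.
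It follows that
\[
B^{m,r}:=\sum_{s\equiv r}\sum_{I\in\cD_s}B_I^m
\]
is $C\omega_{m/2}$ times a model operator of order $m$.
The functions $V_I^m$ form $\bK''$, and the functions $-P^m_{I,L}$ form $\bK'$.
By (\ref{eq:condense}), the coefficients are summable over $m$ and $r$.

Choose a power $m_1$ of $2$ so large that the operator $U$ with kernel
$\E\sum_I(K_I-K_I^{(m_1)})$ satisfies $|Uf|\le Mf$ for all $f$.
This is possible because there are only finitely many scales.
The remainder
\[
R:=T^0-U-\E\sum_{m\le m_1}\sum_rB^{m,r}
\]
has norm $O(1)$ on $L^2$. Its kernel is $\sum_{t\le s_1}R_t$, where
\[
R_t:=\E\sum_{L\in\cD_t}\Big(K_L^{(1)}+\sum_{m\le m_1}\sum_IP^m_{I,L}\Big).
\]
For each $m$, at most $m$ cubes $I$ occur in the last sum.
By (\ref{eq:condense}), the bracket is $O(|L|^{-1})$.
It is also constant on products of children of $L$.
The grid $\cD_{t-1}$ separates two points $x,x'$ with probability $O(2^{-t}|x-x'|)$.
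So $R_t$ is $O(2^{-tn})$, is supported where $|x-y|\lesssim2^t$,
and has Lipschitz constant $O(2^{-t(n+1)})$.
Therefore Lemma \ref{lem:hyt} applies to $R$.
Finally, split the scales in $S^{ij}$ into residue classes modulo $\max(i,j)+1$.
Each class gives twice a strong limit of model operators with $\bK'=0$.
\end{proof}

\subsection{Some reductions of Theorem \ref{thm:main}}

The following result is proved in Section \ref{sec:proofs}.

\begin{theorem}[Basic estimate]\label{thm:basic}
Let $\bK$ be a model kernel and let $\sigma$ be a region.
The following estimates hold with constants independent of the order of $\bK$.
\begin{enumerate}
\item
For $1<p<\infty$, we have $\int_G|S_\sigma f|\lesssim_p|G|^{1/p'}\|f\|_p$.
\item
If $Mf\le1$ on $G$ and $k\in\N$, then
$\int_G|S_\sigma f|\lesssim k|G|+2^{-ck}|G|^{1/2}\|f\|_2$.
\end{enumerate}
\end{theorem}

Let us deduce the first part of Theorem \ref{thm:main}.
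We may assume that $f$ is bounded and has bounded support.
For a finite set $\cQ_0\subset\cQ$, put $\cC^0f:=\max_{Q\in\cQ_0}|T^0[e(Q)f]|$.
Let $Q_x$ attain this maximum.
By Proposition \ref{prop:formula}, both estimates of Theorem \ref{thm:basic}
hold with $\cC^0f$ in place of $|S_\sigma f|$.
The first gives weak type $(p,p)$ for every $p>1$,
and hence strong type by interpolation.

Now let $1<p\le2$, $P:=1/(p-1)$ and
\[
G:=\{\cC^0f>C_1P\}\setminus\{M_pf>1\}.
\]
We claim that $|G|\le\|f\|_p^p$ if $C_1$ is large. Suppose not.
Write $f=\sum_{i\ge0}f_i$, where $f_0:=f\one_{\{|f|\le2^P\}}$ and
$f_i:=f\one_{\{2^{iP}<|f|\le2^{(i+1)P}\}}$ for $i\ge1$.
Then $Mf_i\le2^{-i}$ on $G$ and $\|f_i\|_2^2\le2^{(i+1)P}|G|$.
Apply the second estimate to $2^if_i$ with $k=\lceil C(i+1)P\rceil$. This gives
\[
\int_G\cC^0f_i\lesssim(i+1)2^{-i}P|G|.
\]
Summing over $i$, we get $C_1P|G|\lesssim P|G|$, a contradiction.
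Since $|\{M_pf>1\}|\lesssim\|f\|_p^p$, homogeneity yields
$\|\cC^0f\|_{p,\infty}\lesssim P\|f\|_p$.

Finally, let $Q\in\cQ_0$ and $2^{s_0}\le r<R\le2^{s_1-2}$.
By (\ref{eq:cotlar}) for $T^0$, the integral in the definition of $\cC_K$
is $O(M_{1/2}(\cC^0f)+Mf)$.
The operator $M_{1/2}$ is bounded on $L^p$,
and it is bounded on $L^{p,\infty}$ uniformly for $1\le p\le2$.
Let $s_0\to-\infty$ and $s_1\to\infty$, and let $\cQ_0$ increase to a dense subset of $\cQ$.
Both assertions of Theorem \ref{thm:main}(1) follow.

\section{Cotlar type estimate}\label{sec:cotlar}

Here we control the unmodulated maximal truncation by the classical method.
Let $\bK$ be a dyadic kernel, $H:=H(\bK)$ and $L\in\cD_r$.
If $x,x'\in L$, and if $b$ is supported in $L$ and has mean zero,
then the definition of $H$ gives
\begin{gather}
\sum_{s\ge r}|S_s^\alpha f(x)-S_s^\alpha f(x')|
\le H\sup_{I\supset L}\langle|f|\rangle_I,\label{eq:hx}\\
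\sum_{s\ge r}\big\|\max_\alpha|S_s^\alpha b|\big\|_1\le H\|b\|_1.\label{eq:hy}
\end{gather}

\begin{proposition}\label{prop:cotlar}
Put $Sf:=\max_\alpha|\sum_sS_s^\alpha f|$, and assume that $\|S\|_{2\to2}\le A$.
Then $\|S_\sharp\|_{q\to q}\lesssim_qA+H$ for $1<q<\infty$.
\end{proposition}

\begin{proof}
By (\ref{eq:hy}) and the Calder\'on--Zygmund decomposition,
$S$ is of weak type $(1,1)$ with constant $O(A+H)$.
By (\ref{eq:hx}), $S[f\one_{L^c}]$ has oscillation at most $H\inf_LMf$ on $L$.
So the dyadic sharp function of $Sf$ is $O((A+H)M_2f)$.
Interpolation and the Fefferman--Stein inequality give
$\|S\|_{q\to q}\lesssim_qA+H$ for $1<q<\infty$.

For $x,x'\in L\in\cD_r$, (\ref{eq:hx}) also gives
\[
\Big|\sum_{s>r}S_s^\alpha f(x)\Big|
\le Sf(x')+S[f\one_L](x')+\langle|f|\rangle_L+H\,Mf(x).
\]
Average over $x'\in L$.
For $1<\rho<q$ we obtain $S_\sharp f\lesssim_\rho M(Sf)+(A+H)M_\rho f$,
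which proves the proposition.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:basic}}\label{sec:proofs}

\subsection{Density and tops}

Fix a \emph{width parameter} $m\in\N$, and put
\[
\varrho_I(Q,Q'):=2^{-dm}\|Q-Q'\|_I,\qquad
E(I,Q):=\{x\in G\cap I:\varrho_I(Q_x,Q)\le1\}.
\]

\begin{definition}\label{def:heavy}
Let $k\ge0$. A pair $(x,s)\in G\times\bS$ is \emph{$k$-heavy}
if there are a dyadic cube $I\supset I_s(x)$ and $Q\in\cQ$ with
\[
|E(I,Q)|>2^{-k}|I|,\qquad\varrho_{I_s(x)}(Q_x,Q)\le2^k.
\]
Otherwise it is \emph{$k$-light}.
A region is $k$-heavy or $k$-light if all its pairs are.
\end{definition}

Every pair is $0$-light.
After discarding a null subset of $G$, every pair is $k$-heavy for some $k$.
Heaviness persists when $s$ decreases or $k$ increases.
Lightness persists when $G$ is replaced by a subset or $m$ is decreased.

Suppose that a cube $L_x=I_{s(x)}(x)$, $s(x)\in\bS$, is given for each $x$ in a set $X\subset G$.
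The associated \emph{stopping cubes} are the maximal dyadic cubes
which meet $X$ and properly contain none of the $L_x$.
They are disjoint and cover $X$.
If $L$ is a stopping cube, then $L\subset L_x$ for all $x\in X\cap L$,
and $\hat L\supset L_z$ for some $z\in X$.

\begin{lemma}\label{lem:sparse}
Let $Q\in\cQ$ and $R\ge1$.
Suppose that $(x,s(x))$ is $k$-light and $\varrho_{L_x}(Q_x,Q)\le R$ for all $x\in X$.
Then $|X\cap L|\lesssim R^\nu2^{-k}|L|$ for every stopping cube $L$.
\end{lemma}

\begin{proof}
By (\ref{eq:growth}), $\varrho_{\hat L}(Q_x,Q)\lesssim R$ on $X\cap L$.
So $X\cap L$ is covered by $O(R^\nu)$ sets $E(\hat L,Q')$ with $\varrho_{\hat L}(Q,Q')\lesssim R$.
If $L_z\subset\hat L$, then $\varrho_{L_z}(Q_z,Q')\le CR$.
When $CR\le2^k$, the lightness of $(z,s(z))$ gives $|E(\hat L,Q')|\le2^{-k}|\hat L|$.
When $CR>2^k$, the assertion is trivial.
\end{proof}

\begin{lemma}\label{lem:layer}
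Let $\bK$ be $m$-regular and let $\sigma$ be a $k$-light region of thickness $1$.
Then $\|S_\sigma\|_{p\to p}\lesssim_p2^{-c_pk}$ for $1<p<\infty$.
\end{lemma}

\begin{proof}
Since $|S_\sigma f|\le Mf$, interpolation reduces the proof to $p=2$.
When $\sigma(x)=\{s\}$, write $I_x:=I_s(x)$.
The kernel of $S_\sigma S_\sigma^*$ is
\begin{equation}\label{eq:Gamma}
\Gamma(x,x')=\int K^{\alpha_x}_{I_x}(x,y)\overline{K^{\alpha_{x'}}_{I_{x'}}(x',y)}
\,e(Q_x(y)-Q_{x'}(y))\,dy.
\end{equation}
Let $I_{x'}\subset I_x$ and $\varrho:=\varrho_{I_{x'}}(Q_x,Q_{x'})$.
Split $I_{x'}$ into cubes of depth $m+t$, and replace the two kernels by constants on each.
By (\ref{eq:growth}) and (\ref{eq:vdc}),
$|\Gamma(x,x')|\lesssim|I_x|^{-1}(2^{-t}+2^t\varrho^{-1/d})$.
Optimizing in $t$, and using the trivial bound when $\varrho\le1$, we get
\[
|\Gamma(x,x')|\lesssim|I_x|^{-1}(1+\varrho)^{-1/(2d)}.
\]
Fix $x$. By Lemma \ref{lem:sparse}, the set of $x'$ with $I_{x'}\subset I_x$
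and $\varrho\le R$ has measure $O(R^\nu2^{-k}|I_x|)$.
By symmetry and H\"older's inequality,
\[
\|S_\sigma^*g\|_2^2\lesssim
\int|g|\big(R^{-1/(2d)}Mg+(R^\nu2^{-k})^{1/3}M_{3/2}g\big).
\]
Take $R=2^{k/(2\nu)}$.
\end{proof}

\begin{lemma}\label{lem:tops}
For $k\ge1$ there is a finite family $\cT_k$ of pairs $\ft=(I_\ft,Q_\ft)$,
called tops, with the following properties.
\begin{enumerate}
\item
If $|E(I,Q)|>2^{-k}|I|$ and $I$ has scale at least $\min\bS$,
then $I_\ft\supset I$ and $\varrho_I(Q,Q_\ft)\le2$ for some $\ft\in\cT_k$.
\item
Every $I_\ft$ meets $G$, and $\sum_{\ft}|I_\ft|\le2^k|G|$.
\item
The set $G\cap\bigcup_\ft I_\ft$ has a partition $\{G_{k,i}\}_{i\ge0}$
with $|G_{k,i}|\le\min(1,2^{k-i})|G|$,
such that the cubes $I_\ft$ meeting $G_{k,i}$ have overlap at most $(i+1)2^{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the pairs $(I,Q)$ in (1), select successively one with the largest cube
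for which $E(I,Q)$ is disjoint from the sets already selected.
This process stops, and (1) follows.
Disjointness gives (2), and also $\sum_{I_\ft\subset J}|I_\ft|\le2^k|J|$ for every dyadic $J$.

Put ${\mathcal N}:=\sum_\ft\one_{I_\ft}$.
The rank of $\ft$ is the number of tops, selected up to and including $\ft$,
whose cubes contain $I_\ft$.
The cubes of the tops of rank $r$ partition $\{{\mathcal N}\ge r\}$.
By Chebyshev's inequality, ${\mathcal N}\ge r+2^{k+1}$ on at most half of each of them.
Hence $|\{{\mathcal N}>i2^{k+1}\}|\le2^{k-i}|G|$. Define
\[
G_{k,i}:=G\cap\{i2^{k+1}<{\mathcal N}\le(i+1)2^{k+1}\}.
\]
If several cubes meeting $G_{k,i}$ have a common point,
then all of them contain the smallest one, and hence a common point of $G_{k,i}$.
This proves (3).
\end{proof}

\subsection{Trees and forests}

In this subsection $\bK$ is $m$-regular, $w\in\N\cup\{\infty\}$, $A\ge1$, and
\begin{equation}\label{eq:hyp}
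\|S_{\sharp,w}\|_{q\to q}\lesssim_qA\qquad(1<q<\infty).
\end{equation}

\begin{lemma}\label{lem:forest}
Let $\sigma\subset G_{k,i}\times\bS$ be a $k$-heavy and $(k-1)$-light region
of thickness at most $w$. Put $N:=(i+1)2^{k+1}$.
Then $\sigma$ is a disjoint union of $O(\log^2N)$ regions of thickness at most $m$
and $O(\log N)$ regions $\tau$ with
\[
\|S_\tau\|_{p\to p}\lesssim_p(i+1)2^{-c_pk}A\qquad(1<p<\infty).
\]
\end{lemma}

\begin{proof}
Put $h:=C_0(m+\lceil\log_2N\rceil)$, where the integer $C_0=C_0(n,d)$ is large.

\emph{Step 1. Decomposition.}
Remove the top $h$ scales from each fibre of $\sigma$.
For a remaining pair, define
\[
\cB(x,s):=\{\ft\in\cT_k:I_\ft\supset I_s(x),\ \varrho_{I_s(x)}(Q_x,Q_\ft)\le1\}.
\]
Since $(x,s+h)$ is $k$-heavy, Lemma \ref{lem:tops} and (\ref{eq:growth})
show that $1\le\#\cB(x,s)\le N$.
The set $\cB(x,s)$ increases as $s$ decreases.
So, for $0\le l\le\log_2N$, the condition $2^l\le\#\cB(x,s)<2^{l+1}$
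defines a region, with fibres $[a(x),b(x)]$, say.
Put $\tau(x):=[a(x)+h,b(x)-h]$.
Altogether we have removed $O(\log N)$ regions of thickness at most $h$.
Each of them splits into $O(\log N)$ regions of thickness at most $m$.
It remains to estimate $S_\tau$ for a fixed $l$.

\emph{Step 2. Selection of trees.}
Let $X:=\{x:\tau(x)\ne\emptyset\}$ and $J_x:=I_{b(x)}(x)$.
There are finitely many pairs $(J_x,Q_x)$ with $x\in X$.
Go through representatives $u\in X$ of these pairs in order of decreasing $\ell(J_u)$.
Select $u$ unless some $u'$ selected earlier satisfies
$J_{u'}\supset J_u$ and $\varrho_{J_u}(Q_u,Q_{u'})\le2$.
From now on, $u$ and $u'$ denote selected points.
We obtain a measurable partition $X=\bigcup_uX_u$ with $u\in X_u$ and
\[
J_x\subset J_u,\qquad\varrho_{J_x}(Q_x,Q_u)\le2\qquad(x\in X_u).
\]
By (\ref{eq:growth}),
\begin{equation}\label{eq:close}
\sum_{s\in\tau(x)}\|Q_x-Q_u\|_{I_s(x)}\lesssim2^{dm-h}\le1\qquad(x\in X_u).
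\end{equation}
Put $\cB_u:=\cB(u,b(u))$.
If $u\ne u'$ and $J_u$ meets $J_{u'}$, then $\cB_u\cap\cB_{u'}=\emptyset$.
Otherwise the later of the two points would not have been selected.
Consequently
\begin{equation}\label{eq:count}
\sum_u\one_{J_u}\le N.
\end{equation}

We claim that, if $x\in X_u$, $s\in\tau(x)$, $u'\ne u$ and $I:=I_s(x)$ meets $J_{u'}$, then
\begin{equation}\label{eq:sep}
\varrho_I(Q_u,Q_{u'})\ge c2^h.
\end{equation}
Suppose first that $I\subset J_{u'}$ and that (\ref{eq:sep}) fails.
Every $\ft\in\cB_u\cup\cB_{u'}$ then satisfies
$I_\ft\supset I$ and $\varrho_I(Q_x,Q_\ft)\le3+c2^h$.
If $c$ is small and $C_0$ is large, (\ref{eq:growth}) gives $\ft\in\cB(x,s-h)$.
Thus $\#\cB(x,s-h)\ge2^{l+1}$, which contradicts $s-h\ge a(x)$.
If instead $J_{u'}\subset I$, then $J_{u'}\subset J_u$.
In this case apply what we have just proved to the point $u'\in X_{u'}$,
and use the monotonicity of $\varrho_I$ in $I$.

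\emph{Step 3. A single tree.}
Put $S_u:=\one_{X_u}S_\tau$, and note that $S_uf=S_u[f\one_{J_u}]$.
Form the stopping cubes of $X_u$ with $L_x:=I_{a(x)}(x)$.
Lemma \ref{lem:sparse} gives $|X_u\cap L|\lesssim2^{-k}|L|$ for each of them.
If $x\in X_u\cap L$ and $s\in\tau(x)$, then $L$ has depth at least $h$ in $I_s(x)$.
By (\ref{eq:freeze}), (\ref{eq:close}) and $m$-regularity,
\[
|S_uf(x)|\lesssim\inf_L\big(S_{\sharp,w}[e(Q_u)f]+Mf\big).
\]
Therefore
\begin{equation}\label{eq:tree}
\|S_uf\|_q\lesssim_q2^{-k/q}A\|f\one_{J_u}\|_q\qquad(1<q<\infty).
\end{equation}
The sets $X_u$ are disjoint, so (\ref{eq:count}) gives
\begin{equation}\label{eq:forestq}
\|S_\tau\|_{q\to q}\lesssim_q(2^{-k}N)^{1/q}A\lesssim(i+1)A.
\end{equation}

\emph{Step 4. Orthogonality.}
For $g\in L^2$ put $g_u:=g\one_{X_u}$, $F_u:=S_u^*g_u$ and $W_u:=|F_u|+Mg_u$.
The function $F_u$ is supported in $J_u$.
Let $u\ne u'$ and $J_u\subset J_{u'}$.
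Partition $J_u$ into the maximal dyadic cubes $L$ with $\varrho_L(Q_u,Q_{u'})\le2^{h/2}$.
By (\ref{eq:sep}) these are proper subcubes, so $\varrho_L(Q_u,Q_{u'})\simeq2^{h/2}$.

Let $I=I_s(x)$ meet $L$, where $x\in X_u\cup X_{u'}$ and $s\in\tau(x)$.
By (\ref{eq:sep}) and (\ref{eq:growth}),
we have $I\supset L$ and $\ell(L)/\ell(I)\lesssim2^{-h/(2d)}$.
For $v\in\{u,u'\}$,
\[
e(Q_v(y))F_v(y)=\int_{X_v}\sum_{s\in\tau(x)}
\overline{K^{\alpha_x}_{I_s(x)}(x,y)}\,e(Q_v(y)-Q_x(y))g(x)\,dx.
\]
By $m$-regularity and (\ref{eq:close}), this function has oscillation
$O(\eta\inf_LMg_v)$ on $L$, where $\eta:=2^{m-h/(2d)}\le N^{-2}$.
In particular, $\sup_L|F_v|\lesssim\inf_LW_v$.
Also $|\langle e(Q_u-Q_{u'})\rangle_L|\lesssim\eta$ by (\ref{eq:vdc}). Hence
\[
\Big|\int_LF_u\overline{F_{u'}}\Big|\lesssim\eta\int_LW_uW_{u'}.
\]
Sum over $L$, $u$ and $u'$, and use (\ref{eq:count}) and the dual of (\ref{eq:tree}). We obtain
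\[
\|S_\tau^*g\|_2^2\lesssim\sum_u\|F_u\|_2^2+\eta N\sum_u\|W_u\|_2^2
\lesssim2^{-k}A^2\|g\|_2^2.
\]
Interpolation with (\ref{eq:forestq}) completes the proof.
\end{proof}

\begin{proposition}\label{prop:light}
Fix $1<p<\infty$, and consider the estimate
\begin{equation}\label{eq:light}
\int_G|S_\sigma f|\lesssim_pA2^{-c_pk}|G|^{1/p'}\|f\|_p
\end{equation}
for all $G$, all maps $(Q_x,\alpha_x)$, all $k\ge0$ and all $k$-light regions $\sigma$.
If it holds for thickness at most $\min(m,w)$,
then it holds, with other constants, for thickness at most $w$.
The hypothesis is satisfied whenever $A\ge m$.
\end{proposition}

\begin{proof}
The last assertion follows from Lemma \ref{lem:layer}.
For the first, take $l>k$ and $i\ge0$.
Apply Lemma \ref{lem:forest} to the set of pairs of $\sigma$ over $G_{l,i}$
which are $l$-heavy and $(l-1)$-light.
These sets partition $\sigma$.
For the resulting regions of thickness at most $m$,
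use the hypothesis with $G_{l,i}$ in place of $G$.
For the others, use H\"older's inequality.
The total is at most a constant times $A|G|^{1/p'}\|f\|_p$ times
\[
\sum_{l>k}\sum_{i\ge0}(l+i)^2(i+1)2^{-c_pl}\min(1,2^{l-i})^{1/p'}
\lesssim_p2^{-c_pk/2}.\qedhere
\]
\end{proof}

\subsection{An estimate near $L^1$}

In the next lemma the width parameter $m$ need not be related to the regularity of $\bK$.

\begin{lemma}\label{lem:L1}
Assume that $H(\bK)\lesssim1$, that $\|S_\sharp\|_{2\to2}\lesssim1$, and that $Mf\le1$ on $G$.
Then every $k$-heavy region is a disjoint union of $O(k)$ regions of thickness at most $m$
and $k$ regions $\tau$ with $\int_G|S_\tau f|\lesssim|G|$.
\end{lemma}

\begin{proof}
Define \emph{$l$-dense} pairs in the same way as $l$-heavy pairs,
but with the condition $\varrho_{I_s(x)}(Q_x,Q)\le1$.
No pair is $0$-dense.
After we remove the top $O(k)$ scales, every pair is $k$-dense by (\ref{eq:growth}).
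For $1\le l\le k$, consider the region of remaining pairs
which are $l$-dense but not $(l-1)$-dense, and let $b(x)$ be the top of its fibre.
Remove the top $C_0m$ scales, with $C_0$ large, and call the rest $\tau$.

By Lemma \ref{lem:tops}, we can partition $\{x:\tau(x)\ne\emptyset\}$
into sets $X_\ft$, $\ft\in\cT_l$, on which
$I_\ft\supset I_{b(x)}(x)$ and $\varrho_{I_{b(x)}(x)}(Q_x,Q_\ft)\le3$.
Form the stopping cubes of $X_\ft$ with $L_x:=I_{\min\tau(x)}(x)$.
For each of them, (\ref{eq:growth}) gives $X_\ft\cap L\subset E(\hat L,Q_\ft)$.
The cube $\hat L$ contains some $L_z$.
We have $\varrho_{L_z}(Q_z,Q_\ft)\le1$, and $(z,\min\tau(z))$ is not $(l-1)$-dense. Hence
\[
|X_\ft\cap L|\lesssim2^{-l}|L|.
\]

Let $e(Q_\ft)f\one_{I_\ft}=g+\sum_Bb_B$ be the dyadic Calder\'on--Zygmund decomposition at height $1$.
Then $|g|\lesssim\one_{I_\ft}$ and $\sum_B\|b_B\|_1\lesssim|I_\ft|$,
and the cubes $B$ do not meet $G$.
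By (\ref{eq:hy}), the function
\[
Z:=\sum_B\ \sum_{2^s\ge\ell(B)}\max_\alpha|S_s^\alpha b_B|
\]
has integral $O(|I_\ft|)$.
If $x\in X_\ft\cap L$ and $s\in\tau(x)$, then $I_s(x)$ contains $L$ and is contained in no $B$.
Moreover $\sum_{s\in\tau(x)}\|Q_x-Q_\ft\|_{I_s(x)}\lesssim1$.
So (\ref{eq:freeze}) and (\ref{eq:hx}) give
\[
|S_\tau f(x)|\lesssim\inf_L(S_\sharp g+Z+1).
\]
Thus $\int_{X_\ft}|S_\tau f|\lesssim2^{-l}|I_\ft|$.
Sum over $\ft$, using Lemma \ref{lem:tops}(2).
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:basic}}

Let $\bK=\frac12(\bK'+\bK'')$ be a model kernel of order $m$.
We use primes for the operators associated with $\bK'$ and $\bK''$.
Proposition \ref{prop:cotlar} gives $\|S_\sharp\|_{q\to q}\lesssim_q1$.
Among $m$ consecutive scales, $\bK''$ is nonzero on at most one.
Therefore $S'_{\sharp,m}f\le2S_\sharp f+Mf$.

First apply Proposition \ref{prop:light} to $\bK'$,
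with width parameter $1$, $w=m$ and $A=1$. We obtain
\begin{equation}\label{eq:thin}
\int_G|S'_\tau f|\lesssim_p2^{-c_pk}|G|^{1/p'}\|f\|_p
\end{equation}
for every region $\tau$ of thickness at most $m$ which is $k$-light for the parameter $1$.
This includes the regions of thickness at most $m$ which are $k$-light for the parameter $m$.
For these, Lemma \ref{lem:layer} gives the same bound for $S''_\tau$,
since each fibre contributes at most one scale.

We may therefore apply Proposition \ref{prop:light} a second time, now to $\bK$,
with width parameter $m$, $w=\infty$ and $A=1$. We obtain
\begin{equation}\label{eq:all}
\int_G|S_\sigma f|\lesssim_p2^{-c_pk}|G|^{1/p'}\|f\|_p
\end{equation}
for every region $\sigma$ which is $k$-light for the parameter $m$.
The case $k=0$ is the first assertion of Theorem \ref{thm:basic}.

For the second assertion, split $\sigma$ into three regions.
The pairs which are $k$-light for the parameter $m$ are covered by (\ref{eq:all}) with $p=2$.
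The pairs which are $k$-heavy for the parameter $1$ contribute $O(k|G|)$.
This follows from Lemma \ref{lem:L1} with parameter $1$,
since a single scale contributes at most $Mf\le1$.

To the remaining pairs, apply Lemma \ref{lem:L1} with parameter $m$.
Apart from a contribution $O(k|G|)$, we are left with $O(k)$ regions $\tau$
of thickness at most $m$, all of which are $k$-light for the parameter $1$.
For each of them, $|S''_\tau f|\le1$, and (\ref{eq:thin}) applies with $p=2$.
Since $k2^{-ck}\lesssim2^{-ck/2}$, Theorem \ref{thm:basic} follows.
This also completes the proof of Theorem \ref{thm:main}(1).

\subsection{Necessity of the Dini condition}

We prove Theorem \ref{thm:main}(2).
Take a nonzero smooth function $\psi\ge0$ supported in $\{1\le|z|\le2\}$, and put
\[
K(z):=c\sum_{k\ge1}\omega(4^{-k})2^{-kn}\psi(2^{-k}z)e(|z|^2).
\]
The Fourier transform of $e(|z|^2)$ is bounded.
Hence the Fourier transform of $\psi(2^{-k}z)e(|z|^2)$ is bounded uniformly in $k$,
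and convolution with $K$ is bounded on $L^2$.
The size condition is clear.
If $|z|\simeq2^k$ and $t:=|z-z'|/|z|\le1/2$, then
\[
|K(z)-K(z')|\lesssim c\,|z|^{-n}\omega(4^{-k})\min(1,4^kt)\le2c\,|z|^{-n}\omega(t)
\]
by monotonicity and subadditivity.
So (\ref{eq:smooth}) holds if $c$ is small.

Let $f(y):=e(-|y|^2)\one_{\{|y|\le2^{N+2}\}}$.
For $|x|\le2^N$, choose $Q(y):=2x\cdot y$.
Then $K(x-y)e(Q(y))f(y)=e(|x|^2)|K(x-y)|$ for $|x-y|\le2^{N+1}$. Thus
\[
\cC_Kf\gtrsim\sum_{k=1}^N\omega(4^{-k})
\]
on a set of measure comparable to $\|f\|_p^p$.
The sum tends to infinity when $\|\omega\|_{\rm Dini}=\infty$,
so no weak type estimate can hold.

\section{Extension to rough homogeneous kernels}\label{sec:rough}

In this section $n\ge2$ and $I_0:=[-\frac12,\frac12]^n$.
Functions on $S^{n-1}$ are extended to $\R^n\setminus\{0\}$ with homogeneity of degree zero.

\subsection{An oscillatory integral}

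\begin{lemma}\label{lem:osc}
There is $c>0$ with the following property.
Let $|\Omega_1|,|\Omega_2|\le1$, and let $\Phi$ be supported in $I_0$ with $\|\Phi\|_{C^1}\le1$.
Let $\theta\in\cQ$ satisfy $\Lambda:=\|\theta\|_{I_0}\ge1$,
and let $v_1,v_2\in4I_0$ satisfy $|v_1-v_2|\ge\Lambda^{-c}$. Then
\[
\left|\int\Omega_1(y-v_1)\Omega_2(y-v_2)\Phi(y)e(\theta(y))\,dy\right|\lesssim\Lambda^{-c}.
\]
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is large.
Put $\rho:=\Lambda^{-c_1}$ with $c_1$ small, and assume that $\delta:=|v_1-v_2|\ge\rho$.
After a rigid motion, $v_1=0$, $v_2=(\delta,0,\dots,0)$,
and $\Phi$ is supported in a fixed cube $B$ with $\|\theta\|_B\simeq\Lambda$.
Write $y=(y_1,r\zeta)$ with $r>0$ and $\zeta\in S^{n-2}$.
For fixed $\zeta$ we use the coordinates
\[
a:=\frac{y_1}r,\qquad b:=\frac{y_1-\delta}r.
\]
Thus $y=\frac{\delta}{a-b}(a,\zeta)$ and $dy=\delta^n(a-b)^{-n-1}\,da\,db\,d\zeta$.
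The factor $\Omega_1(y)$ does not depend on $b$,
and $\Omega_2(y-v_2)$ does not depend on $a$.
We have $\partial_a=-\frac r\delta(y-v_2)\cdot\nabla$ and $\partial_b=\frac r\delta\,y\cdot\nabla$.
Consequently
\[
\partial_a\partial_b\theta=-\frac{r^2}{\delta^2}\,\Theta,\qquad
\Theta:=\big(1+(y-v_2)\cdot\nabla\big)(y\cdot\nabla\theta)\in\cQ.
\]
On $\cQ$, the operator $y\cdot\nabla$ annihilates only the constants,
and $1+(y-v_2)\cdot\nabla$ is invertible.
Hence $\sup_B|\Theta|\simeq\Lambda$.
By (\ref{eq:vdc}), the set
\[
Y:=\{y\in B:r\ge\rho,\ |\Theta(y)|\ge\rho\Lambda\}
\]
satisfies $|B\setminus Y|\lesssim\rho^{1/d}$.

For each $\zeta$, tile the $(a,b)$-plane by squares of side $\eta:=\Lambda^{-2/5}$.
Keep the squares which contain a point $(a_0,b_0)$ corresponding to a point of $Y$.
The rest of the integral is $O(\rho^{1/d})$.
On a kept square, $a-b\gtrsim\rho$ and $|a|+|b|\lesssim\rho^{-1}$.
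So there are $O(\rho^{-2}\eta^{-2})$ kept squares.
On each of them the amplitude $\Phi(y)\delta^n(a-b)^{-n-1}$ has $C^1$ norm $O(\rho^{-C})$, and
\[
\theta=\theta_1(a)+\theta_2(b)+\mu(a-a_0)(b-b_0)+O(\rho^{-C}\Lambda\eta^3),
\qquad|\mu|\gtrsim\rho^3\Lambda.
\]
By Plancherel's theorem,
$|\iint g_1(a)g_2(b)e(\mu ab)\,da\,db|\le|\mu|^{-1/2}\|g_1\|_2\|g_2\|_2$.
The integral over a kept square is therefore at most
\[
C\rho^{-C}\eta^2\big(\Lambda^{-1/2}\eta^{-1}+\Lambda\eta^3+\eta\big)
\lesssim\rho^{-C}\eta^2\Lambda^{-1/10}.
\]
The total is $O(\rho^{1/d}+\rho^{-C}\Lambda^{-1/10})$.
This is a negative power of $\Lambda$ if $c_1$ is small.
\end{proof}

\subsection{Decomposition of the kernel}

Take $\chi\in C_c^\infty((\frac1{32},\frac18))$ with $\sum_s\chi(2^{-s}r)=1$ for $r>0$. Put
\[
k_s^\Omega(z):=\Omega(z)|z|^{-n}\chi(2^{-s}|z|)=\int_{S^{n-1}}\Omega(\zeta)\mu_s^\zeta\,d\zeta,
\]
where $\mu_s^\zeta$ is the measure $\chi(2^{-s}r)\,dr/r$ on the ray $\{r\zeta\}$.
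The set $\cO$ is weak-$*$ separable,
and sharp and smooth truncations differ by $O(Mf)$.
So Theorem \ref{thm:rough} reduces to a uniform $L^p$ bound for
\begin{equation}\label{eq:roughmax}
\max_{\Omega,Q,\tau}\Big|\sum_{s\in\tau}k_s^\Omega*[e(Q)f]\Big|.
\end{equation}
Here $\Omega$ and $Q$ run over finite subsets of $\cO$ and $\cQ$,
and $\tau$ runs over the subintervals of a finite interval $\bS$.

Take a smooth function $\varphi$ supported in $\{|z|\le1/16\}$ with $\int\varphi=1$.
Put $\varphi_t:=2^{-tn}\varphi(2^{-t}\cdot)$ and $\psi_t:=\varphi_t-\varphi_{t+1}$.
As in \cite{DR}, we write
\[
k_s^\Omega=k_s^\Omega*\varphi_s+\sum_{j\ge1}k_s^\Omega*\psi_{s-j}.
\]
Since $\int\Omega=0$, the first term equals $\int\Omega(\zeta)\lambda_s^\zeta\,d\zeta$.
Here $\lambda_s^\zeta:=(\mu_s^\zeta-\bar\mu_s)*\varphi_s$,
and $\bar\mu_s$ is the mean of $\mu_s^\zeta$ over $\zeta$.
The functions $\lambda_s^\zeta$ are the $L^1$-normalized dilates
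of a smooth, compactly supported function of mean zero.
Thus $\sum_{s\in\bS}\lambda_s^\zeta$ defines a smooth Calder\'on--Zygmund operator,
uniformly in $\zeta$.
Its partial sums differ from its sharp truncations by $O(Mf)$.
Theorem \ref{thm:main} and Minkowski's inequality dispose of this term.

Now fix $j\ge1$.
Take a smooth function $\beta$ supported in $\{|z|\le1/4\}$ with $\int\beta=1$.
For $I\in\cD_s$ with center $c_I$ and $s\in\bS$, put $\beta_I:=\beta(2^{-s}(\cdot-c_I))$ and
\[
K_I^\Omega(x,y):=c_0\int k_s^\Omega(x-z)\beta_I(z)\psi_{s-j}(z-y)\,dz.
\]
This function is supported in $I\times I$ and has mean zero in each variable.
It is $O(c_0/|I|)$, and its gradient is $O(c_02^{j-s}/|I|)$.
For small $c_0$ we thus have a $j$-regular dyadic kernel with index $\alpha=\Omega$.
Averaging $S_s^\Omega f$ over the translates of the grid gives $c_0k_s^\Omega*\psi_{s-j}*f$.
We shall prove that every region satisfies
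\begin{equation}\label{eq:roughgoal}
\int_G|S_\sigma f|\lesssim_pj\,|G|^{1/p'}\|f\|_p\quad(1<p<\infty),\qquad
\int_G|S_\sigma f|\lesssim2^{-cj}|G|^{1/2}\|f\|_2.
\end{equation}
After averaging, these are weak type bounds for the $j$-th piece of (\ref{eq:roughmax}).
Marcinkiewicz interpolation gives the $L^p$ bound $C_p2^{-c_pj}$ for that piece.
Summation over $j$ then proves Theorem \ref{thm:rough}.

\begin{lemma}\label{lem:unmod}
We have $\|S_{\sharp,1}\|_{2\to2}\lesssim2^{-j/2}$ and $\|S_\sharp\|_{2\to2}\lesssim j^22^{-j/2}$.
\end{lemma}

\begin{proof}
Let ${\mathcal H}$ be the dual of the space of mean zero functions in $L^2(S^{n-1})$.
Regard $\Omega\mapsto S_s^\Omega f(x)$ as an element ${\mathbf S}_sf(x)$ of ${\mathcal H}$.
We first estimate ${\mathbf S}_s$, and by scaling we may take $s=0$.
Put $g:=(\sum_{I\in\cD_0}\beta_I)\,(\psi_{-j}*f)$.
We have $\int|\widehat{\mu_0^\zeta}(\xi)|^2\,d\zeta\lesssim(1+|\xi|)^{-1}$
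and $|\widehat{\psi_{-j}}(\xi)|^2\lesssim2^{-j}|\xi|$.
Hence, in terms of Sobolev norms,
\[
\|{\mathbf S}_0f\|_{L^2({\mathcal H})}\lesssim\|g\|_{H^{-1/2}}
\lesssim\|\psi_{-j}*f\|_{H^{-1/2}}\lesssim2^{-j/2}\|f\|_2.
\]
The bound for $S_{\sharp,1}$ will follow once we have summed the scales in $\ell^2$.

By cancellation, ${\mathbf S}_s=\sum_{a,b\ge0}\Delta_{s-a}{\mathbf S}_s\Delta_{s-b}$.
The ${\mathcal H}$-valued kernel of ${\mathbf S}_s$ has gradient $O(2^{(n+1)j-s}/|I|)$ on $I\times I$.
So the term with indices $a,b$ has norm at most a constant times
\[
\varepsilon_{a,b}:=\min(2^{-j/2},2^{(n+1)j-\max(a,b)}).
\]
For fixed $a$ and $b$, these terms applied to $f$ are martingale differences in $s$.
By orthogonality and Doob's inequality,
$\|S_\sharp\|_{2\to2}\lesssim\sum_{a,b}\varepsilon_{a,b}\lesssim j^22^{-j/2}$.

Finally, the estimate for ${\mathbf S}_0$ can be sharpened in the same way as it was proved.
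Since also $|\widehat{\psi_{-j}}(\xi)|\lesssim\min(2^{-j}|\xi|,1)$, it gives
\[
\|{\mathbf S}_sf\|_{L^2({\mathcal H})}^2\lesssim
\int\frac{\min(2^{s-j}|\xi|,1)^2}{1+2^s|\xi|}\,|\hat f(\xi)|^2\,d\xi.
\]
The sum of these weights over $s\in\Z$ is $O(2^{-j})$, which proves the bound for $S_{\sharp,1}$.
\end{proof}

\begin{lemma}\label{lem:roughlayer}
Every region $\sigma$ of thickness $1$ satisfies $\|S_\sigma\|_{2\to2}\lesssim2^{-cj}$.
\end{lemma}

\begin{proof}
For $I=I_0$ we have
\begin{equation}\label{eq:super}
K_{I_0}^\Omega(x,y)=c_0\int\psi_{-j}(z)\,\beta(y+z)k_0^\Omega(x-z-y)\,dz.
\end{equation}
This is a superposition, of total mass $O(1)$,
of functions $\Omega(v-y)\Phi(y)$ as in Lemma \ref{lem:osc}, with $|v-x|\le2^{-j-3}$.
We first note that, for all $\theta\in\cQ$ and all $I$,
\begin{equation}\label{eq:pure}
\Big|\int K_I^\Omega(x,y)e(\theta(y))\,dy\Big|\lesssim2^{-cj}.
\end{equation}
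By scaling, we may take $I=I_0$.
If $\|\theta\|_{I_0}\le2^{j/2}$, then $|\psi_{-j}*e(\theta)|\lesssim2^{-j/2}$ on $I_0$.
Otherwise use Lemma \ref{lem:osc} with $\Omega_2=1$.

At the cost of a factor $2j$, assume that all scales in $\sigma$ are congruent modulo $2j$.
We estimate $\|S_\sigma^*g\|_2^2$ by means of the kernel (\ref{eq:Gamma}).
If $I_{x'}\subsetneq I_x$, then $K_{I_x}^{\alpha_x}(x,\cdot)$
has oscillation at most $2^{-j}/|I_x|$ on $I_{x'}$.
So (\ref{eq:pure}) gives $|\Gamma(x,x')|\lesssim2^{-cj}/|I_x|$.
These pairs, and the symmetric ones, contribute $O(2^{-cj}\int|g|Mg)$.

It remains to treat the pairs with $I_x=I_{x'}$, one cube at a time.
We may assume that this cube is $I_0$.
Choose a maximal $1$-separated set $\{Q_\gamma\}\subset\cQ$ for $\|\cdot\|_{I_0}$.
Partition the points $x$ into sets $X_\gamma$ on which $\|Q_x-Q_\gamma\|_{I_0}\le1$.
For $x\in X_\gamma$, Cauchy's estimates on the unit polydisc give an expansion
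\[
e(Q_x(y)-Q_\gamma(y))=\sum_\kappa c_\kappa(x)y^\kappa,\qquad|c_\kappa(x)|\lesssim1.
\]
Since $|y^\kappa|\le2^{-|\kappa|}$ on $I_0$,
Lemma \ref{lem:unmod} yields $\|\one_{X_\gamma}S_\sigma\|_{2\to2}\lesssim2^{-j/2}$.

Put $R:=2^{j/(2\nu)}$.
The pairs $\gamma,\gamma'$ with $\|Q_\gamma-Q_{\gamma'}\|_{I_0}\le R+2$
contribute $O(R^\nu2^{-j})$ to the squared norm.
For the other pairs, $\|Q_x-Q_{x'}\|_{I_0}\ge R$.
By (\ref{eq:super}) and Lemma \ref{lem:osc},
we then have $|\Gamma(x,x')|\lesssim R^{-c}$ whenever $|x-x'|\ge2R^{-c}$.
Since $|\Gamma|\lesssim1$ everywhere, Schur's test bounds their contribution by $CR^{-c}$.
\end{proof}

\subsection{Conclusion of the proofs of Theorem \ref{thm:rough} and Corollary \ref{cor:H1}}

We prove (\ref{eq:roughgoal}), using the width parameter $m=j$.
By Lemma \ref{lem:unmod} and Proposition \ref{prop:cotlar},
(\ref{eq:hyp}) holds with $A=j$ and $w=\infty$.
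Proposition \ref{prop:light} with $k=0$ gives the first estimate.

For the second, take $k:=\lceil j/4\rceil$.
Proposition \ref{prop:light} also handles the $k$-light part of $\sigma$.
From the $k$-heavy part, remove the top $(d+2)j$ scales.
Lemma \ref{lem:roughlayer} handles these.
Call the rest $\tau$.
If $\tau(x)\ne\emptyset$, then Lemma \ref{lem:tops} and (\ref{eq:growth}) provide $\ft\in\cT_k$
such that $I_\ft\supset I_s(x)$ for all $s\in\tau(x)$ and
\[
\sum_{s\in\tau(x)}\|Q_x-Q_\ft\|_{I_s(x)}\lesssim2^{-j}.
\]
By (\ref{eq:freeze}),
$|S_\tau f(x)|\lesssim S_\sharp[e(Q_\ft)f\one_{I_\ft}](x)+2^{-j}Mf(x)$.
Lemmas \ref{lem:tops}(3) and \ref{lem:unmod} now give
\[
\|S_\tau f\|_{L^2(G_{k,i})}\lesssim\big((i+1)2^k\big)^{1/2}j^22^{-j/2}\|f\|_2.
\]
Multiply by $|G_{k,i}|^{1/2}$ and sum over $i$.
The result is $O(j^42^{(k-j)/2}|G|^{1/2}\|f\|_2)$.
This proves (\ref{eq:roughgoal}), and hence Theorem \ref{thm:rough}.

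We turn to Corollary \ref{cor:H1}.
We use a familiar rescaling of atoms (compare \cite{FP}).
By \cite{CW}, $\Omega=\sum_ic_ia_i$ with $\sum_i|c_i|<\infty$.
Each $a_i$ has mean zero, is supported in a cap of some radius $\rho\le2$,
and is bounded by $\rho^{1-n}$.
It suffices to bound $\cC_a$ uniformly over such atoms $a$.
By Theorem \ref{thm:rough}, we may assume that $\rho<1/2$.

Let $D$ be the linear map which fixes the center of the cap
and multiplies its orthogonal complement by $\rho$. Put
\[
\tilde k(z):=\rho^{n-1}a(Dz)|Dz|^{-n}.
\]
On the support of $\tilde k$ we have $|Dz|\simeq|z|$.
Therefore $\tilde k(z)=\tilde a(z)|z|^{-n}$ with $|\tilde a|\lesssim1$.
The integral of $\tilde k$ over $\{1<|Dz|<R\}$ vanishes,
and it differs from $\log R\int_{S^{n-1}}\tilde a$ by $O(1)$.
Letting $R\to\infty$, we see that $\int\tilde a=0$.
Since $\cQ$ is invariant under $D$, a change of variables gives
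\[
(\cC_af)\circ D\lesssim\cC_{\tilde a}[f\circ D]+M[f\circ D].
\]
The last term accounts for the change of truncations.
Theorem \ref{thm:rough} now completes the proof.

\end{document}
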